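# Collapse or dispersal: the fate of unstable viscous stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jang and Tice proved that viscous Lane–Emden stars with $6/5<\gamma<4/3$ are unstable. We determine what the instability leads to. Every other spherically symmetric solution with the star's mass and at most its energy either collapses or disperses, and the initial gravitational energy decides which. In particular, an arbitrarily small uniform compression of the star causes collapse. This follows from a final-state theorem for data of any size. The same theorem shows that a viscous white dwarf collapses if and only if its mass is at least the Chandrasekhar mass, whatever its initial state. For constant viscosity the collapse time may be infinite. For the unstable polytropes we prove that it is finite once any positive kinematic viscosity is added.

## 1. Introduction

### 1.1. Previous results

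Jang and Tice [JT] showed that, for $6/5<\gamma<4/3$, some small perturbations of a Lane–Emden star leave a fixed neighbourhood of it under the Navier–Stokes–Poisson flow. Related local instability theorems are in [J, CLW, LW]. The following was known about the later evolution.

* **Expansion.** Cheng, Cheng and Lin [CCL] found an invariant set of expanding inviscid solutions that has the star on its boundary. Cao [Cao], extending [KL], constructed global viscous weak solutions in that set, with a slightly different boundary condition. Their expansion was proved conditionally on global regularity.
* **Collapse.** Special collapsing inviscid solutions were constructed in [GHJ, GHJS], far from equilibrium. In August 2026, Lin and Wu [LW] reported knowing of no rigorous construction of collapse from data arbitrarily close to an unstable Lane–Emden star. Chen and Lin [CL] constructed special collapsing inviscid white dwarfs with masses slightly above the Chandrasekhar mass.
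* **Convergence to equilibrium.** This is known for small perturbations of stable viscous stars [LXZ, CLW] and for models with a solid core [DZ]. Large global classical solutions are known for a degenerate viscosity law [WZZ].

To my knowledge, the results below are the first to prove collapse from small perturbations of these stars, and the first to classify the final states of viscous stars for large data.

### 1.2. The model

The gas fills a ball $r<R(t)$ with a stress-free surface. It has density $\rho$ and radial velocity $u$. The shear and bulk viscosities are $\varepsilon(1+k\rho)$ and $\delta(1+k\rho)$, where $\varepsilon,\delta>0$ and $k\ge0$. **The case $k=0$ is the model of [JT].** We assume
$$P\in C^1[0,\infty),\quad P(0)=0,\quad P'>0\text{ on }(0,\infty),\quad \int_0^1\frac{P(s)}{s^2}ds<\infty,$$
and $P(\rho)\asymp\rho^\gamma$ for $\rho\ge1$, with $\gamma>6/5$. This covers the polytropes $P=K_0\rho^\gamma$ and Chandrasekhar's white dwarf law
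$$P'(\rho)=\tfrac43\rho^{2/3}(1+\rho^{2/3})^{-1/2}.\tag{1.1}$$

Write $dV=4\pi r^2dr$ and $m=\int_0^r\rho\,dV$. Norms are taken with respect to $dV$. For a radial field $\phi$ put
$$\theta_\phi=\phi_r+2\phi/r,\qquad \sigma_\phi=\phi_r-\phi/r,\qquad |\nabla\phi|^2=\phi_r^2+2\phi^2/r^2=\tfrac13\theta_\phi^2+\tfrac23\sigma_\phi^2 .$$
Set $\theta=\theta_u$, $\nu=\delta+\frac43\varepsilon$, $\mu=(1+k\rho)1_{r<R}$, and
$$\mathfrak a(u,\phi)=\int\mu\left(\delta\,\theta_u\theta_\phi+\tfrac43\varepsilon\,\sigma_u\sigma_\phi\right)dV,\qquad D=\mathfrak a(u,u).$$
With $j(\rho)=\rho\int_0^\rho P(s)s^{-2}ds$, the energy is $E=K+U-W$, where
$$K=\frac12\int\rho u^2dV,\qquad U=\int j(\rho)\,dV,\qquad W=\int\frac{\rho m}{r}dV=\frac12\int_0^\infty\frac{m^2}{r^2}dr .$$

The initial density $\rho^{\rm in}$ is bounded, positive a.e. on $(0,R^{\rm in})$, and zero beyond. It has mass $M$. The initial velocity $u^{\rm in}$ has finite kinetic energy. The initial values of $E$ and $W$ are $E_0$ and $W_0$.

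**Definition.** A *solution* on $[0,T)$ is a triple $(\rho,u,R)$ with the following properties on compact time intervals.

1. $R>0$ is absolutely continuous and $\dot R=u(t,R)$. The density $\rho\ge0$ has mass $M$, vanishes for $r>R$, and is bounded on $\{r\ge a\}$ for each $a>0$. It is weakly continuous in time in $L^\gamma$, and $(\rho,R)(0)=(\rho^{\rm in},R^{\rm in})$.
2. $u(t)$ is an $H^1$ field on the ball, extended by $\dot RR^2/r^2$ outside. Also $K\in L^\infty$ and $D\in L^1$.
3. $m_t+um_r=0$, and for all $\phi\in C_c^1([0,T)\times[0,\infty))$ with $\phi(t,0)=0$,
$$\int\rho^{\rm in}u^{\rm in}\phi|_{t=0}\,dV+\iint\left(\rho u\phi_t+\rho u^2\phi_r+P\theta_\phi-\frac{\rho m\phi}{r^2}\right)dVdt=\int\mathfrak a(u,\phi)\,dt.\tag{1.2}$$
4. $E$ agrees a.e. with a right-continuous function $\mathcal E\le E_0$ such that $\mathcal E+\int_0^tD$ is nonincreasing.

These are finite-energy weak solutions. The stress-free condition is contained in (1.2). The strong solutions of [JT] belong to this class.

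A solution **collapses** if $W(t)\to\infty$ as $t\uparrow T\le\infty$. By (2.4) below, this forces $\int_{r<a}\rho^\gamma dV\to\infty$ for every $a>0$. It **disperses** if $T=\infty$ and $\|\rho(t)\|_\gamma\to0$. It is **maximal** if $T=\infty$ or it collapses.

An **equilibrium** is a radial $\bar\rho\ge0$ in $L^1\cap L^\gamma$, possibly zero, such that $P(\bar\rho)=\Pi[\bar\rho]$, where
$$\Pi[\rho](r)=\int_r^\infty\rho m\,s^{-2}ds.$$
Its energy is $U-W$.

### 1.3. Results

**Theorem 1 (existence).** All initial data as above have a maximal solution.

**Theorem 2 (final states).** Suppose that each energy level contains at most countably many equilibria. This holds for polytropes with $\gamma\ne4/3$ and for (1.1). Then every maximal solution either collapses, or is global and satisfies
$$\rho(t)\to\bar\rho\ \text{ in }L^\gamma,\qquad \operatorname*{ess\,lim}_{t\to\infty}K(t)=0 .$$
Here $\bar\rho$ is an equilibrium with mass at most $M$ and energy $\lim\mathcal E$.

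**Theorem 3 (fate of the unstable star).** Let $P=K_0\rho^\gamma$ with $6/5<\gamma<4/3$. Let $\rho_*$ be the Lane–Emden star of mass $M$, with energies $E_*,U_*,W_*$. Suppose $E_0\le E_*$.

* If $W_0>W_*$, every maximal solution collapses.
* If $W_0<W_*$, every maximal solution disperses.
* If $W_0=W_*$, the data are $(\rho_*,0)$.

In particular, the data $(\lambda^3\rho_*(\lambda r),0)$ collapse for every $\lambda>1$ and disperse for every $0<\lambda<1$. For $k=0$, small perturbations along the growing mode of [JT] collapse for one sign of the amplitude and disperse for the other.

**Theorem 4 (collapse time).** Let $P=K_0\rho^\gamma$ with $6/5<\gamma<4/3$, and consider any collapsing solution.

* If $k>0$, then $T<\infty$.
* If $k=0$, then either $T<\infty$, or $\max_{[0,t]}W\ge c\,t^{(5\gamma-6)/(5\gamma-4)}$ for all large $t$.

**Theorem 5 (the Chandrasekhar limit).** Let $k=0$, let $P$ be given by (1.1), and let $M_{\rm Ch}$ be the Chandrasekhar mass.

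* If $M<M_{\rm Ch}$, every maximal solution is global, has bounded radius, and converges in $L^\gamma$ to the equilibrium of mass $M$.
* If $M\ge M_{\rm Ch}$, every maximal solution collapses, and $\liminf_{t\uparrow T}m(t,a)\ge M_{\rm Ch}$ for every $a>0$.

For polytropes with $\gamma>4/3$ and $k=0$, the first conclusion holds for every mass.

I do not prove that $T<\infty$ when $k=0$, and I do not treat the inviscid or nonradial problems. Uniqueness is neither claimed nor needed, since the theorems apply to every maximal solution.

The proofs use the potential-well idea of [PS, CCL], the compactness method of Lions and of Feireisl–Petzeltová [FP], and the integrated momentum equation of Kazhikhov–Shelukhin [KS]. The main difficulty is that energy could concentrate at the centre or escape to infinity. We exclude both without any uniform bound on the density or the radius.

## 2. Preliminaries

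Constants may depend on $P,\varepsilon,\delta,k$ and the data. The function $j$ is strictly convex, $j'(0)=0$, $j'\ge P/\rho$, and $j\asymp\rho^\gamma$ for $\rho\ge1$.

**Inverse divergence.** Put $\mathcal If=r^{-2}\int_0^rfs^2ds$. Then $\theta_{\mathcal If}=f$, and
$$\|\nabla\mathcal If\|_2=\|f\|_2,\qquad \|\nabla\mathcal If\|_\infty\le C\|f\|_\infty,\qquad |\mathcal If|\le Cr^{-1/2}\|f\|_2 .$$
Since $u=\mathcal I\theta$, we have
$$ru^2\le CD,\qquad |\mathfrak a(u,\phi)|\le CD^{1/2}\left(\|\nabla\phi\|_2+\|\nabla\phi\|_\infty\right).\tag{2.1}$$
We will often use
$$\psi_a=\mathcal I(3\cdot1_{r<a})=\min(r,a^3/r^2).$$
By mollification, (1.2) holds for all $\phi$ that have compact time support in $(0,T)$ and satisfy $\phi(t,0)=0$, $\phi_r\in L^\infty$ and $\phi_t\in L^2_tL^\infty_r$.

**Gravity.** Fubini's theorem gives $\int g\,\mathcal If\,dV=\int f\left(\int_r^\infty g\,ds\right)dV$. In particular,
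$$\int\frac{\rho m\phi}{r^2}dV=\int\Pi\,\theta_\phi\,dV=-\frac12\int_0^\infty m^2\Big(\frac{\phi}{r^2}\Big)_rdr,\tag{2.2}$$
$$\frac{M^2-m^2}{8\pi R^4}\le\Pi=\int_r^\infty\frac{d(m^2)}{8\pi s^4}\le\frac{M^2}{8\pi r^4}.\tag{2.3}$$
Hölder's inequality gives $m\le C\|\rho\|_\gamma r^{3-3/\gamma}$. Applying it on $r<a$,
$$W\le C\|\rho1_{r<a}\|_\gamma^2\,a^{5-6/\gamma}+\frac{M^2}{2a}.\tag{2.4}$$
On any family of densities with mass at most $M$ and bounded $U$,
$$m\le\hat m:=\min(M,Cr^{3-3/\gamma}),\qquad \int_0^\infty\hat m^2r^{-2}dr<\infty,\tag{2.5}$$
because $\gamma>6/5$. On such a family, dominated convergence shows that $W$ is weakly continuous in $L^\gamma$. It also gives a function $\omega$, tending to $0$ as $a\to0$, such that
$$\Big|\int\Pi\,\theta_\phi\,dV\Big|\le\omega(a)\quad\text{whenever }|\nabla\phi|\le C\min(1,a/r).\tag{2.6}$$
Thus $W(t)$ is continuous along a solution. By lower semicontinuity of $U$, for **every** $t$,
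$$U-W\le\mathcal E,\qquad U(t)+\int_0^tD\le E_0+W(t).\tag{2.7}$$

**Lemma 2.1.** For each $\Lambda$ there is $\eta>0$ such that $W(t_1)\le\Lambda$ and $\int_{t_1}^{t_2}D^{1/2}\le\eta$ imply $W\le\Lambda+1$ on $[t_1,t_2]$.

*Proof.* While $W\le\Lambda+1$, (2.7) bounds $U$. Choose $a$ with $\frac12\int_0^a\hat m^2r^{-2}dr\le\frac14$. The remaining part of $W$ satisfies
$$\Big|\frac d{dt}\,\frac12\int_a^\infty\frac{m^2}{r^2}dr\Big|=\Big|\int_{r>a}\frac{\rho um}{r^2}dV\Big|\le Ca^{-5/2}D^{1/2}.$$
Choose $\eta$ with $Ca^{-5/2}\eta\le\frac14$ and use the continuity of $W$. ∎

**Lemma 2.2.** Every equilibrium is bounded.

*Proof.* An equilibrium is continuous and nonincreasing on $r>0$. Since it lies in $L^\gamma$,
$$p_*:=\inf\{p\ge0:\bar\rho=O(r^{-p})\text{ as }r\to0\}\le3/\gamma.$$
Where $\bar\rho>0$ we have $(j'(\bar\rho))_r=-\bar m/r^2$.

Suppose $p_*\ge2$. Integration gives $\bar\rho^{\gamma-1}=O(r^{2-p})$ for all $p\in(p_*,3)$, so $(2-\gamma)p_*\ge2$. This contradicts $p_*\le3/\gamma$ and $\gamma>6/5$. Hence $p_*<2$, so $\bar m/r^2$ is integrable at $0$ and $\bar\rho$ is bounded. ∎

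The equilibria are therefore the classical ones, and we can use the following facts.

**Polytropes** [Ch]. The nonzero equilibria are the Lane–Emden stars $c\bar\rho_1(c^{(2-\gamma)/2}r)$, $c>0$. Put $q=3(\gamma-1)$. By (2.2) they satisfy $W=3\int P\,dV=qU$. Their masses and energies are
$$M_1c^{(3\gamma-4)/2},\qquad (4-3\gamma)U_1c^{(5\gamma-6)/2},\tag{2.8}$$
with $M_1,U_1>0$. For $\gamma\ne4/3$, distinct equilibria have distinct energies.

**White dwarfs** [LY]. For each $M'<M_{\rm Ch}$ there is exactly one equilibrium of mass $M'$. It minimizes $U-W$ at that mass, and there are no other equilibria. Every density of mass $M'$ satisfies (see [CL, §1.2])
$$W\le(M'/M_{\rm Ch})^{2/3}(U+4M').\tag{2.9}$$
The minimal energy is negative, since $\lambda^3\rho(\lambda r)$ has $U=O(\lambda^2)$ and $W\asymp\lambda$ for bounded $\rho$ and small $\lambda$. Replacing a minimizer by $\rho(r/\lambda)$, $\lambda>1$, multiplies the mass and $U$ by $\lambda^3$, and $W$ by $\lambda^5$. So the minimal energy decreases strictly with the mass. Again distinct equilibria have distinct energies.

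**Renormalization** [DL]. Suppose that, on $r>0$, $y$ is locally bounded and $y_t+\operatorname{div}(yu)=f\in L^1_{\rm loc}$. Since $u\in L^2_tH^1_{\rm loc}$,
$$\beta(y)_t+\operatorname{div}(\beta(y)u)=(\beta(y)-y\beta'(y))\theta+\beta'(y)f\tag{2.10}$$
for $\beta\in C^1$. By approximation this also holds for $\beta(y)=y_+$, with $\beta'=1_{y>0}$.

## 3. Proof of Theorem 2

**Proposition 3.1.** Let $T=\infty$, $t_n\to\infty$ and $\sup_nW(t_n)<\infty$. Then $E_\infty=\lim\mathcal E$ is finite, and a subsequence of $\rho(t_n)$ converges in $L^\gamma$ to an equilibrium $\bar\rho$ of mass at most $M$ and energy $E_\infty$. Along this subsequence $U(t_n)\to U[\bar\rho]$ and $W(t_n)\to W[\bar\rho]$.

*Proof.* **Step 1: the mass distribution freezes.** By (2.7), $E_\infty>-\infty$ and $\int_0^\infty D<\infty$. A subscript $n$ denotes evaluation at time $t_n+t$, with $0\le t\le1$. Then $\int_0^1D_n\to0$. By Lemma 2.1 and (2.7), $W_n$ and $U_n$ are uniformly bounded.

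Since $\gamma>6/5$, the function $r^{-1/2}$ is locally in the dual of $L^\gamma$. Hence (2.1) gives
$$\int\rho_n|u_n|\,dV\le CD_n^{1/2},\qquad \int_{r>a}\rho_nu_n^2\,dV\le CD_n/a.\tag{3.1}$$

Pass to a subsequence with $\rho(t_n)\rightharpoonup\bar\rho$ in $L^\gamma$. The functions $m_n$ are locally equicontinuous in $r$, and $\iint|\partial_tm_n|\,dr\,dt\to0$ by (3.1). So $m_n(t,r)\to\bar m(r)$ locally uniformly on $[0,1]\times[0,\infty)$. By (2.3) and (2.5), $W_n\to W[\bar\rho]$ uniformly, and $\Pi_n\to\bar\Pi:=\Pi[\bar\rho]$ uniformly on each set $\{r\ge a\}$.

**Step 2: test functions.** Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$, and put $\beta(\rho)=\rho/(1+\rho)$. We claim that
$$\iint\chi\left[\rho_nu_n^2(\mathcal Ig_n)_r+(P(\rho_n)-\Pi_n)g_n\right]dVdt\to0\tag{3.2}$$
in each of the following cases.

* **(A)** $g_n=g(r)$ is bounded and has bounded support.
* **(B)** $g_n=f(r)\beta(\rho_n)$, where $f$ is smooth, zero near $0$, and constant for large $r$.

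In both cases $g_n$ is bounded in $L^2\cap L^\infty$, because $\beta^2\le\min(1,\rho)$. So $\mathcal Ig_n$ is uniformly bounded. In case (B), (2.10) gives
$$\partial_t\mathcal Ig_n=-g_nu_n+\mathcal I\left(f'\beta(\rho_n)u_n+f\beta(\rho_n)^2\theta_n\right).$$
This vanishes near $r=0$ and is bounded by $CD_n^{1/2}$.

Insert $\phi=\chi\,\mathcal Ig_n$ in (1.2). By (2.1) and (3.1), the viscous term and the term containing $\phi_t$ tend to zero. This proves (3.2). If $g_n$ vanishes on a fixed neighbourhood of $0$, the kinetic term in (3.2) also tends to zero.

**Step 3: the limit is an equilibrium.** Put $\tilde\rho=P^{-1}(\bar\Pi)$ and take $0\le f\in C_c^\infty(0,\infty)$. Subtract case (A), with $g=f\beta(\tilde\rho)$, from case (B). This gives
$$\iint\chi f\,\big(\beta(\rho_n)-\beta(\tilde\rho)\big)\big(P(\rho_n)-P(\tilde\rho)\big)\,dVdt\to0 .$$
The product of the two differences is nonnegative. On $\operatorname{supp}f$ it is at least $c_\eta(1+\rho_n^\gamma)$ wherever $|\rho_n-\tilde\rho|\ge\eta$. Thus $\rho_n\to\tilde\rho$ in $L^\gamma_{\rm loc}((0,1)\times(0,\infty))$. By Step 1, $\tilde\rho=\bar\rho$. So $\bar\rho$ is an equilibrium.

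**Step 4: no energy remains at the centre or at infinity.** Use (A) with $\mathcal Ig=\psi_a$. By (3.1) and (2.6),
$$\limsup_n\iint_{r<a}\chi\left(\rho_nu_n^2+3P(\rho_n)\right)dVdt\le\omega(a).$$
Next use (B) with $0\le f\le1$, $f=0$ for $r<L$, and $f=1$ for $r>2L$. By (2.3) and $\beta(\rho)\le\rho$,
$$\limsup_n\iint_{r>2L}\chi\,\beta(\rho_n)P(\rho_n)\,dVdt\le CL^{-4}.$$
For every $\eta>0$ we have $j\le\eta\rho+C_\eta\beta P$. Combining these bounds with Step 3 and (3.1),
$$\int\chi K_n\,dt\to0,\qquad \int\chi U_n\,dt\to U[\bar\rho]\int\chi\,dt.$$
Hence $E_\infty=U[\bar\rho]-W[\bar\rho]$.

**Step 5: convergence at the times $t_n$.** By (2.7), $U(t_n)\le\mathcal E(t_n)+W(t_n)\to U[\bar\rho]$. With lower semicontinuity this gives $U(t_n)\to U[\bar\rho]$. By Lemma 2.2, $j'(\bar\rho)$ is bounded, and it tends to zero at infinity. Therefore
$$\int\left[j(\rho(t_n))-j(\bar\rho)-j'(\bar\rho)(\rho(t_n)-\bar\rho)\right]dV\to0 .$$
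The integrand is nonnegative, and it is at least $c_\eta|\rho(t_n)-\bar\rho|^\gamma$ where $|\rho(t_n)-\bar\rho|\ge\eta$. The complementary set contributes at most $2M\eta^{\gamma-1}$ to $\|\rho(t_n)-\bar\rho\|_\gamma^\gamma$. So $\rho(t_n)\to\bar\rho$ in $L^\gamma$. ∎

*Proof of Theorem 2.* Suppose a maximal solution does not collapse. Then $T=\infty$ and $\liminf W<\infty$. The finite limit points of the continuous function $W(t)$ form an interval. By Proposition 3.1 and the hypothesis, this interval is countable. So it is a single point, and $W$ is bounded.

Proposition 3.1 now applies to every sequence $t_n\to\infty$. For each fixed $r$, the limit points of $m(t,r)$ also form a countable interval. Thus $m(t,r)$ converges, and the limiting equilibrium does not depend on the sequence. Finally, $K=\mathcal E-U+W$ a.e., and the right side tends to zero. ∎

## 4. Proof of Theorem 3

Here $q=3(\gamma-1)<1$. We need the following form of the variational characterization of $\rho_*$; compare [CCL].

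**Lemma 4.1.** Every radial density of mass $M$ satisfies
$$U-W\ge F(W):=U_*(W/W_*)^q-W .$$
Moreover $F(W)<F(W_*)=E_*$ for $W\ne W_*$.

*Proof.* The quotient
$$J=W\,\|\rho\|_1^{-(5\gamma-6)/q}\,U^{-1/q}$$
is invariant under $\rho\mapsto c\rho(\lambda\,\cdot)$. By weak compactness and (2.5), $W$ attains its maximum among radial densities with $\|\rho\|_1\le1$ and $U\le1$. By scaling, the maximizer also maximizes $J$.

Any maximizer of $J$ satisfies the Euler–Lagrange equation
$$j'(\rho)=c_1\left(|x|^{-1}*\rho-c_2\right)_+,\qquad c_1>0.$$
Since $\gamma\ne2$, a constant multiple of it is an equilibrium. So the maximizers are exactly the functions $c\rho_*(\lambda\,\cdot)$, and the inequality follows. Finally, $F$ is strictly concave, and $F'(W_*)=0$ because $W_*=qU_*$. ∎

**The dichotomy.** If $W_0=W_*$ and $E_0\le E_*$, the lemma shows that the initial kinetic energy is zero and that $\rho^{\rm in}$ is a maximizer with the same mass and $U$ as $\rho_*$. Hence $\rho^{\rm in}=\rho_*$.

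Now let $W_0\ne W_*$. Then $\mathcal E(t)<E_*$ for every $t>0$. Otherwise $u=0$ on an initial time interval, and (1.2) makes $\rho^{\rm in}$ an equilibrium of mass $M$, which must be $\rho_*$.

By (2.7), $F(W(t))\le\mathcal E(t)<E_*$. So $W(t)-W_*$ never changes sign.

By (2.8), every nonzero equilibrium of mass at most $M$ has energy at least $E_*$. The only possible limit in Theorem 2 is therefore $\bar\rho=0$, and in that case $W\to0$. If $W_0>W_*$, this is impossible, so the solution collapses. If $W_0<W_*$, collapse is impossible, so the solution disperses.

**Dilations.** The data $(\lambda^3\rho_*(\lambda r),0)$ have $W_0=\lambda W_*$ and $E_0=F(\lambda W_*)<E_*$ for $\lambda\ne1$.

**The growing mode.** Use the enclosed mass $x\in(0,M)$ as coordinate. Let $e^{\lambda_\sharp t}(\rho_\sharp,v_\sharp)$ be the mode of [JT, Theorem 2.1]. It has $\lambda_\sharp>0$ and $\rho_\sharp/\rho_*\in L^\infty$. As in [JT], consider data
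$$\rho=\rho_*+\iota\rho_\sharp+O(\iota^2\rho_*),\qquad v=\iota v_\sharp+O_{L^2(dx)}(\iota^2).$$
The functional $H=U-W$ is smooth in $\rho/\rho_*\in L^\infty(0,M)$ near $1$, and $\rho_*$ is a critical point. The energy identity for the linearized equations gives
$$\int v_\sharp^2\,dx+H''(\rho_\sharp,\rho_\sharp)=-\lambda_\sharp^{-1}\mathfrak a(v_\sharp,v_\sharp)<0 .$$
Hence $E_0\le E_*-c\iota^2$ for small $\iota$. On the other hand,
$$E_0\ge F(W_0)\ge E_*-C(W_0-W_*)^2.$$
Therefore $W_0-W_*=c'\iota+O(\iota^2)$ with $c'\ne0$, and the two signs of $\iota$ lie on opposite sides of the dichotomy. ∎

## 5. Proof of Theorem 4

Suppose $T=\infty$ and $W\to\infty$. For a function $\psi(r)$ put $S_\psi=\int(P-\Pi)\theta_\psi\,dV$. By (2.2) and (2.7),
$$S_{\psi_b}\le qU-W+\frac{M^2}{2b}\le qE_0-(1-q)W+\frac{M^2}{2b}.\tag{5.1}$$
Suppose $S_\psi\le-A<0$ on an interval $I$ of length $\ell<\infty$. Test (1.2) with $\psi$ times the tent function of height one on $I$. This gives
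$$\frac{A\ell}2\le\int_I\left[\frac2\ell\Big|\int\rho u\psi\,dV\Big|+\int\rho u^2(\psi_r)_+dV+|\mathfrak a(u,\psi)|\right]dt.\tag{5.2}$$

**The case $k>0$.** The function $G=1+E_0-\mathcal E$ is nondecreasing, and $1\le G\le1+E_0+W$. Since $W\to\infty$, there are $c_0>0$ and $t_0$ such that
$$qE_0-(1-q)W\le-2c_0G\qquad(t\ge t_0).$$
Let $g\ge1$, and let $I\subset(t_0,\infty)$ be a bounded open interval on which $g\le G<2g$. Then $\int_ID\le g$. With $b=M^2/(2c_0g)$, (5.1) gives $S_{\psi_b}\le-c_0g$ on $I$.

Because $k>0$, we have $\int\rho u^2r^{-2}dV\le CD$. Since $r\psi_b\le b^2$ and $b\le C$,
$$\Big|\int\rho u\psi_b\,dV\Big|\le Cb^2D^{1/2},\qquad \int_{r<b}\rho u^2dV\le Cb^2D,\qquad |\mathfrak a(u,\psi_b)|\le CD^{1/2}.$$
Then (5.2) gives
$$g\ell\le C\left(g^{-3/2}\ell^{-1/2}+g^{-1}+(g\ell)^{1/2}\right),$$
and hence $\ell\le C/g$. The intervals $\{t>t_0:2^n\le G<2^{n+1}\}$, $n\ge0$, therefore have finite total length. They cover $(t_0,\infty)$, which is a contradiction.

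**The case $k=0$.** Fix $b=M^2/2$. For large $t$, (5.1) gives $S_{\psi_b}\le-2$ on $I=(t/2,t)$. Put $\Lambda=\max_{[0,t]}W$, which we may assume is at least $1$. By (2.7), $U$ and $\int D$ are at most $C\Lambda$ up to time $t$.

Take $a=c\Lambda^{-2/(5\gamma-6)}<b$ with $c$ small. By (2.2) and $m\le C\Lambda^{1/\gamma}r^{3-3/\gamma}$,
$$\int\Pi\,\theta_{\psi_a}dV\le C\Lambda^{2/\gamma}a^{5-6/\gamma}\le1 .$$
So $\psi=\psi_b-\psi_a$ satisfies $S_\psi\le-1$ on $I$. It also satisfies $\psi_r\le3\cdot1_{r>a}$ and $0\le\psi\le\sqrt{br}$. By (2.1) and (5.2),
$$t\le C\left((\Lambda/t)^{1/2}+\Lambda/a+(\Lambda t)^{1/2}\right).$$
Hence $t\le C\Lambda^{(5\gamma-4)/(5\gamma-6)}$. ∎

## 6. Proof of Theorem 5

We must show that no mass escapes to infinity. Here and in Section 7 we use the identity
$$\delta\theta_u\theta_\phi+\tfrac43\varepsilon\sigma_u\sigma_\phi=\nu\theta_u\theta_\phi-4\varepsilon r^{-2}(ru\phi)_r .\tag{6.1}$$

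**Proposition 6.1.** Let $k=0$, and suppose $P(\rho)\le C\rho^{\gamma_0}$ for $\rho\le1$, with $\gamma_0>4/3$. If $T=\infty$ and $W$ is bounded, then $R$ is bounded.

*Proof.* The quantities $K$, $U$ and $\int_0^\infty D$ are bounded. The volume $V=\frac{4\pi}3R^3$ is bounded below. By (2.5), we can fix $a>0$ with $m(t,2a)\le M/4$ for all $t$.

**Step 1: a weighted volume.** Put
$$B=\int_r^\infty\rho u\,ds,\qquad Z=\int_r^\infty\frac{2\rho u^2}{s}\,ds\ge0.$$
Test (1.2) with $\mathcal If$, where $f\in C_c^\infty((0,\infty)^2)$, and use (6.1). Since $uB_r=-\rho u^2$, we obtain
$$B_t+uB_r=P-\Pi-Z-(\nu\theta-4\varepsilon\dot R/R)1_{r<R}.$$
In particular $B\in W^{1,1}_{\rm loc}$. Set
$$\kappa=\frac{4\varepsilon}{3\nu}\in(0,1),\qquad w=1_{r<R}\,V^{-\kappa}e^{B/\nu}.$$
Using $\dot R=u(t,R)$, we find
$$w_t+\operatorname{div}(wu)=w(P-\Pi-Z)/\nu .\tag{6.2}$$
For $r\ge a$ we have $|B|\le CK^{1/2}\le C$. So $w\asymp V^{-\kappa}$ on $a\le r<R$.

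**Step 2: a barrier.** Fix $T'<\infty$ and put $\bar V=\max_{[0,T']}V$. The constants below do not depend on $T'$. Define
$$p=\max\Big(0,\frac4{3\gamma_0}-\kappa\Big)<1-\kappa,\qquad \zeta(x)=A\bar V^p(M-x)^{-1/\gamma_0},\qquad y=w-\rho\,\zeta(m).$$
The last product is zero where $\rho=0$. On $\{y>0,\ r\ge a\}$ we have
$$\rho^{\gamma_0}\le CA^{-\gamma_0}(M-m)V^{-4/3}.$$
Fix $A$ large. Then $\rho\le1$ on this set, and $P\le\Pi/2$ there by (2.3).

The function $\rho\min(\zeta(m),n)$ solves the continuity equation. Subtract that equation from (6.2), apply (2.10) to the positive part, and let $n\to\infty$. On $r>a$ this gives
$$(y_+)_t+\operatorname{div}(y_+u)=1_{y>0}\,w(P-\Pi-Z)/\nu\le-\frac{\Pi\,y_+}{2\nu}.\tag{6.3}$$

**Step 3: integration.** Choose smooth cutoffs with values in $[0,1]$. Let $\xi(r)$ vanish for $r\le a$ and equal $1$ for $r\ge2a$. Let $g(x)$ vanish for $x\le M/4$ and equal $1$ for $x\ge M/2$. Then $\xi g(m)=g(m)$. Put
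$$Y_1=\int g(m)\,y_+\,dV,\qquad Y_2=\int\xi\,(1-g(m))\,y_+\,dV .$$
Both are at most $CV^{1-\kappa}$.

The function $m$ is transported by the flow, and $\Pi\ge cV^{-4/3}$ where $m\le M/2$. So (6.3) and (2.1) give
$$\dot Y_1\le0,\qquad \dot Y_2\le CV^{-\kappa}D^{1/2}-cV^{-4/3}Y_2 .$$
Let $\eta>0$. Whenever $Y_2\ge\eta\bar V^{1-\kappa}$ we have $V\ge c_\eta\bar V$, and therefore
$$\dot Y_2\le\bar V^{-\kappa}\left(C_\eta D^{1/2}-c\eta\bar V^{-1/3}\right)\le C_\eta\bar V^{1/3-\kappa}D .$$
Since $D$ is integrable,
$$Y_1+Y_2\le C+\eta\bar V^{1-\kappa}+C_\eta\bar V^{1/3-\kappa}\quad\text{on }[0,T'].$$
On the other hand,
$$cV^{1-\kappa}-C\le\int\xi w\,dV\le Y_1+Y_2+\int_0^M\zeta\,dx.$$
Taking the maximum over $[0,T']$,
$$\bar V^{1-\kappa}\le C\left(1+\bar V^p+\eta\bar V^{1-\kappa}\right)+C_\eta\bar V^{1/3-\kappa}.$$
For small $\eta$ this bounds $\bar V$ independently of $T'$. ∎

*Proof of Theorem 5.* Proposition 6.1 applies to (1.1), with $\gamma_0=5/3$, and to polytropes with $\gamma>4/3$. Together with Theorem 2, it shows that a maximal solution which does not collapse has bounded radius and converges to an equilibrium of mass exactly $M$.

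For white dwarfs with $M<M_{\rm Ch}$, (2.7) and (2.9) bound $W$. For polytropes with $\gamma>4/3$, optimizing (2.4) gives $W\le CU^{1/q}$ with $q>1$, and (2.7) again bounds $W$. In both cases the solution converges.

If $M\ge M_{\rm Ch}$, there is no equilibrium of mass $M$, so the solution collapses. Applying (2.9) to $\rho1_{r<a}$ gives
$$W\le\Big(\frac{m(t,a)}{M_{\rm Ch}}\Big)^{2/3}(E_0+W+4M)+\frac{M^2}{2a}.$$
Divide by $W$ and let $t\uparrow T$ to obtain the concentration statement. ∎

## 7. Proof of Theorem 1

We approximate the star by finitely many shells, in the spirit of Hoff's Lagrangian difference scheme [H].

**Step 1: the scheme.** Put $h=M/N$, $x_i=ih$ and $\hat x_i=x_i-h/2$. The unknowns are radii $0=r_0<r_1<\dots<r_N=R$, with velocities $v_i=\dot r_i$.

On the shell $A_i=\{r_{i-1}<r<r_i\}$ set
$$\rho=\rho_i:=h/|A_i|,\qquad \theta=\theta_i:=-\dot\rho_i/\rho_i,\qquad \mu_i=1+k\rho_i.$$
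Set $\rho=\theta=0$ for $r>R$, and $u=\mathcal I\theta$. Then $u(r_i)=v_i$, the equation $m_t+um_r=0$ holds exactly, and (2.1) is valid.

We require, for all Lipschitz $\phi$ with $\phi(0)=0$,
$$\sum_ih\Big(\dot v_i+\frac{\hat x_i}{r_i^2}\Big)\phi(r_i)=\int P\theta_\phi\,dV-\mathfrak a(u,\phi).\tag{7.1}$$
By (6.1), the right side equals
$$\sum_i\Big[4\pi r^2\phi\,\big(P(\rho_i)-\nu\mu_i\theta_i+4\varepsilon\mu_iu/r\big)\Big]_{r_{i-1}}^{r_i}.$$
It depends on $\phi$ only through the values $\phi(r_i)$, so (7.1) is a system of ODEs. Initially $r_i$ encloses mass $x_i$ of $\rho^{\rm in}$, and $v_i$ is the mass average of $u^{\rm in}$ over $A_i$.

Put $\tilde m=\sum_ih1_{r\ge r_i}$, so that $0\le m-\tilde m\le h$, and
$$\tilde K=\frac12\sum_ihv_i^2,\qquad \tilde W=\sum_i\frac{h\hat x_i}{r_i}=\frac12\int\frac{\tilde m^2}{r^2}dr .$$
Taking $\phi=u$ gives
$$\frac d{dt}(\tilde K+U-\tilde W)=-D.\tag{7.2}$$
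By Jensen's inequality and (2.5), the initial energy is at most $E_0+o(1)$. The ODE solution continues as long as $\tilde W$ stays bounded.

The proof of Lemma 2.1 applies to $\tilde W$, uniformly in $N$. Combined with (7.2), it gives a time $\tau(\Lambda)>0$ such that
$$\tilde W(t)\le\Lambda\ \Longrightarrow\ \text{the solution exists and }\tilde W\le\Lambda+1\text{ on }[t,t+\tau(\Lambda)].\tag{7.3}$$

Pass to a subsequence along which $\sup_{[0,S]}\tilde W_N$ has a limit in $[0,\infty]$ for every rational $S>0$. The supremum counts as infinite if the solution does not reach time $S$. Let $T$ be the supremum of those $S$ for which the limit is finite. By (7.3), $T>0$.

Fix $T'<T$. On $[0,T']$, the quantities $\tilde K$, $U$ and $\int D$ are bounded uniformly for large $N$. By (2.1), the functions $r_i^{3/2}$ are uniformly $\frac12$-Hölder in time. By (2.5), $r_i$ is bounded below when $x_i$ is. We pass to further diagonal subsequences without comment.

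**Step 2: density bounds.** In (7.1) take $\phi(r_l)=1_{l\ge i}/(4\pi r_l^2)$. Define
$$\Theta(\rho)=\nu(\log\rho+k\rho),\qquad B_i=\sum_{l\ge i}\frac{hv_l}{4\pi r_l^2},\qquad y_i=\Theta(\rho_i)-B_i.$$
The result is
$$\dot y_i=-P(\rho_i)-4\varepsilon(1+k\rho_i)\frac{v_i}{r_i}+G_i,\tag{7.4}$$
where
$$G_i=\sum_{l\ge i}\frac h{4\pi}\Big(\frac{2v_l^2}{r_l^3}+\frac{\hat x_l}{r_l^4}\Big)-4\varepsilon\int_{r_i}^R\mu\sigma_u\frac{dr}r .$$
Consider the indices with $r_i\ge a$. By Cauchy–Schwarz, the supremum and the total variation in $i$ are at most $C_a$ for $B_i$. For $G_i$ and $v_i/r_i$ they are at most $g(t):=C_a(1+D^{1/2})$, which is bounded in $L^2(0,T')$.

While $r_i\ge a$ and $y_i$ exceeds a large constant, we have $k\rho_i\le Cy_i\le C'\rho_i$. Then (7.4) gives
$$\dot y_i\le-cy_i^\gamma+Cgy_i.$$
On any interval $[t_1,t]$ where this holds,
$$y_i(t)^{1-\gamma}\ge c\left(y_i(t_1)^{1-\gamma}+t-t_1\right).$$
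If $r_i(t)\ge2a$, then $r_i\ge a$ on $[(t-t_a)_+,t]$ for some fixed $t_a>0$. Going backwards from $t$, one of three things happens: $y_i$ reaches the large constant, time $0$ is reached, or a time $t_a$ elapses. In each case the last inequality bounds $y_i(t)$. **So $\rho$ is bounded on $\{r\ge2a\}$, uniformly in $N$.**

**Step 3: compactness of the density.** Regard $\rho_i$ and $y_i$ as step functions of $x\in(x_{i-1},x_i]$, and fix $x_*>0$. For $x\ge x_*$, (7.4) now gives $|\dot y|\le Cg$. Hence $\rho(t,x)\asymp\rho(0,x)$.

We have $\rho=\Theta^{-1}(y+B)$, and $\Theta^{-1}$ is Lipschitz on each half-line $(-\infty,C]$. Subtract (7.4) at $x$ and at $x+z$. Gronwall's inequality and the variation bounds give
$$\int_{x_*}^{M-z}|y(t,x+z)-y(t,x)|\,dx\le C\int_{x_*}^{M-z}|y(0,x+z)-y(0,x)|\,dx+Cz .$$
Initially $1/\rho_N$ consists of cell averages of $1/\rho^{\rm in}\in L^1(0,M)$. So it converges in $L^1$ and is bounded below. The right side therefore tends to zero with $z$, uniformly in $N$.

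The same translation estimate follows for $\log\rho$. Also $\partial_t\log\rho=-\theta$ is bounded in $L^2((0,T')\times(x_*,M))$. By the Kolmogorov–Riesz and Arzelà–Ascoli theorems, $\log\rho_N$ converges in $C([0,T'];L^1(x_*,M))$. So do $\rho_N$ and the uniformly integrable functions $1/\rho_N$.

We may also assume $R_N\to R$ uniformly. The radius enclosing mass $x$ satisfies
$$\frac{4\pi}3r_N^3=\frac{4\pi}3R_N^3-\int_x^M\frac{dx'}{\rho_N},$$
so it converges uniformly for $x\ge x_*$. For continuous $f$,
$$\int_{m_N>x_*}f\rho_N\,dV=\int_{x_*}^Mf(r_N)\,dx,\qquad \int_{m_N>x_*}\rho_N^2\,dV=\int_{x_*}^M\rho_N\,dx .$$
These identities give weak convergence and convergence of norms. Hence the Eulerian functions $\rho_N1_{m_N>x_*}$ converge strongly in $L^2$.

Since $x_*$ is arbitrary, $\rho_N(t)\to\rho(t)$ in $L^1$ for every $t$. By (2.5), $\tilde W_N(t)\to W(t)$. By Step 2, $P(\rho_N)$ and $j(\rho_N)$ converge strongly away from $r=0$.

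**Step 4: passage to the limit.** Let $\theta_N\rightharpoonup\theta$ in $L^2$ and set $u=\mathcal I\theta$. Then $u_N\rightharpoonup u$ in $L^2_tH^1_{\rm loc}(0,\infty)$. The equations $m_t+um_r=0$ and $4\pi R^2\dot R=\int\theta\,dV$ pass to the limit. The $m_N$ are equicontinuous in time in $L^1(dr)$, so $\rho$ is weakly continuous in $L^\gamma$.

We have $\sqrt{\mu_N}\to\sqrt\mu$ in $L^2$ and $\sqrt{\mu_N}\nabla u_N\rightharpoonup\sqrt\mu\nabla u$ in $L^2$. So the viscous term converges and the dissipation is lower semicontinuous.

Equation (7.1) can be written as
$$\frac d{dt}\int u\phi\,d\tilde m=\int(u\phi_t+u^2\phi_r)\,d\tilde m+\frac12\int\tilde m^2\Big(\frac\phi{r^2}\Big)_rdr+\int P\theta_\phi\,dV-\mathfrak a(u,\phi).\tag{7.5}$$
The measures $u_Nd\tilde m_N$ are uniformly bounded. By (7.5), their time derivatives are bounded in $L^2_tH^{-2}_{\rm loc}(0,\infty)$. By the Aubin–Lions lemma they converge strongly in $L^2_tH^{-1}_{\rm loc}$, as do the measures $d\tilde m_N$. Pairing twice with $u_N$ gives, on $r>0$,
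$$u_N\,d\tilde m_N\to\rho u\,dV,\qquad u_N^2\,d\tilde m_N\to\rho u^2\,dV .$$

To treat the centre, take $\phi=\min(r,a)$ in (7.5). Since $\theta_\phi\ge0$,
$$\int_0^{T'}\Big(\int_{r<a}u^2d\tilde m+3\int_{r<a}P\,dV\Big)dt\le Ca+C\omega(a)+C\sup_t\Big(\int\mu\min(1,a^2/r^2)\,dV\Big)^{1/2}.$$
The right side tends to zero with $a$, uniformly in $N$, because $R$ and $\|\rho\|_\gamma$ are bounded. So neither kinetic energy nor pressure concentrates at the centre. Since $j\le C(\rho+P)$, neither does internal energy.

Consequently (7.5) converges to (1.2), and $\tilde K_N+U_N-\tilde W_N\to E$ in distributions. By (7.2), $\dot E+D\le0$ and $E\le E_0$. The limit is a solution on $[0,T)$.

**Step 5: maximality.** Suppose $T<\infty$ and $W(t)\le\Lambda$ at some $t<T$. Then $\tilde W_N(t)\le\Lambda+1$ for large $N$, and (7.3) gives $T\ge t+\tau(\Lambda+1)$. Hence $W(t)\to\infty$ as $t\uparrow T$. ∎
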